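\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\jb}[1]{\langle#1\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\De}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}

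\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Small energy scattering around the vortex]{Small energy scattering around the abelian Higgs vortex with equivariant symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The degree-one vortex of the 2D abelian Higgs model is shown to be asymptotically stable, with scattering, under equivariant perturbations which are small only in the energy space. This holds for all couplings close to the self-dual one. The proof combines a normal form, Strichartz estimates improved by the symmetry, and the Fermi golden rule.
\end{abstract}

\maketitle

\section{Introduction}

We study the long time behavior of the abelian Higgs equations
\EQ{\label{eq:AH}
\begin{cases}
D_0^2\phi-D_1^2\phi-D_2^2\phi=\frac\la2(1-|\phi|^2)\phi,\\
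\dot E+(\p_2B,-\p_1B)=\im(\bar\phi D\phi),\qquad \nabla\cdot E=\im(\bar\phi D_0\phi),
\end{cases}}
for $(\phi,A):\R^{1+2}\to\C\times\R^3$. Here $D_j=\p_j-iA_j$, $D=(D_1,D_2)$, $E_j=\dot A_j-\p_jA_0$, $B=\p_1A_2-\p_2A_1$, and $\la>0$ is the coupling constant. The system is gauge invariant and conserves
\[
\mathcal E=\frac12\int_{\R^2}|D_0\phi|^2+|D\phi|^2+|E|^2+B^2+\frac\la4(1-|\phi|^2)^2\,dx.
\]
The vortex is the static solution $\phi=U(r)e^{i\theta}$, $A=a(r)d\theta$, where
\[
-\De U+b^2U=\tfrac\la2(1-U^2)U,\qquad -(a'/r)'=bU^2,\qquad b:=(1-a)/r,
\]
and $U,a$ go from $0$ at $r=0$ to $1$ at $r=\I$. In the self-dual case $\la=1$ it is the unique such solution of $U'=bU$, $a'=r(1-U^2)/2$. For $\la$ near $1$, by the vortex we mean the continuation of this solution (see Section \ref{sec:2}).

The flow preserves the equivariant form
\[
\phi=e^{i\theta}(U+\al+i\be),\qquad A=A_0\,dt-\mu\,dr+(a+r\zeta)\,d\theta,
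\]
where $A_0$ and $u=(\al,\zeta,\be,\mu)$ are real functions of $(t,r)$. The momentum $p=(p_1,\dots,p_4)$ is defined by $D_0\phi=e^{i\theta}(p_1+ip_3)$ and $E_1+iE_2=e^{i\theta}(-p_4+ip_2)$. The energy space for the perturbation is
\EQ{\label{eq:H}
\cH=\{(u,p):\ e^{i\theta}(u,p)\in H^1(\R^2)\times L^2(\R^2)\}.}
We work in Stuart's gauge \cite{St}. The gauge condition and the Gauss law read
\EQ{\label{eq:con}
U\be+(\p_r+\tfrac1r)\mu=0,\qquad (U+\al)p_3-\be p_1+(\p_r+\tfrac1r)p_4=0.}
Our question is whether every small perturbation in $\cH$ is radiated away.

The vortex is one of the basic examples of a topological soliton. For the static theory see \cite{JT,BC}, and for global existence see \cite{BM}. Linear stability was proved by Gustafson and Sigal \cite{GS}, and orbital stability by Gustafson \cite{Gu}. Asymptotic stability was obtained only recently, by L\"uhrmann, Palacios, Pusateri, Schlag and Shahshahani \cite{L1,L2,L3}. They treat $\la=1$ and equivariant perturbations which are small in $H^N\times H^{N-1}$, $N\gg1$, and in $\jb{x}^{-1}(H^2\times H^1)$, and they obtain decay rates by the space-time resonance method. The linearized equation has an internal mode, which decays only by nonlinear radiation damping \cite{Si,SW}; see \cite{AI} for numerical results on the vortex. In the energy space, this mechanism was treated by Bambusi and Cuccagna \cite{BaCu} for 3D Klein--Gordon equations with nonlinearity of at least cubic order. For the $\phi^4$ kink, Kowalczyk, Martel and Mu\~noz \cite{KMM} proved local decay of odd perturbations. The quadratic equation in 3D was studied in weighted spaces by L\'eger and Pusateri \cite{LP}.

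There are three obstacles to scattering in $\cH$. The quadratic terms are not localized, and in two dimensions even cubic terms are critical. Some quadratic terms contain derivatives, while no regularity can be spent. Finally, the internal mode decays slowly. We follow the idea of Guo and Nakanishi \cite{GN}, who obtained small energy scattering for the radial Zakharov system by combining the normal form \cite{Sh} with the radial-improved Strichartz estimates \cite{GW}. It was applied to the quadratic Klein--Gordon equation in 3D and 4D in \cite{GuSh}. Here the improvement takes the form $r^{1/2}u\in L^4_tL^\I_x$. As in \cite{L3}, the normal form is taken with respect to a flat operator, and the potential is handled by local decay. Our flat operator is the one on the line. The gauge structure then supplies exactly the derivative which the normal form loses.

\begin{thm}\label{thm}
Let $\la$ be sufficiently close to $1$. If $(u,p)(0)\in\cH$ satisfies \eqref{eq:con} and $\e:=\|(u,p)(0)\|_{\cH}$ is sufficiently small, then the solution is global, $\|(u,p)(t)\|_\cH\lec\e$, and it converges to the vortex: the quantity
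\[
d(t):=\|\jb{r}^{1/2}u(t)\|_{L^\I}+\|\jb{r}^{-1/2}(u/r,\p_ru,p)(t)\|_{L^2(\R^2)}
\]
tends to $0$ as $t\to\pm\I$, and $\int_\R d(t)^4dt\lec\e^2$. Moreover, $\Psi:=(\al,e^{i\theta}\zeta,\be,e^{i\theta}\mu)$ scatters. Namely, with $m^2=\operatorname{diag}(\la,1,1,1)$, the free equation $(\p_t^2-\De+m^2)\Psi^\pm=0$ has unique solutions such that
\EQ{\label{eq:scat}
\lim_{t\to\pm\I}\big[\|\Psi(t)-\Psi^\pm(t)\|_{H^1(\R^2)}+\|\dot\Psi(t)-\dot\Psi^\pm(t)\|_{L^2(\R^2)}\big]=0.}
\end{thm}

\begin{rem}
Compared with \cite{L3}, the theorem needs no weight and no additional regularity, and it is not confined to the self-dual coupling. It does not give the decay rates obtained there for localized data. As in \cite{L3}, perturbations without symmetry are not treated.
\end{rem}

\begin{rem}
What we use from \cite{L1,L2,L3} is stated in Lemma \ref{lem:known}. It rests on the interval arithmetic of \cite{L1}, and we need no further computation. The nonlinear result of \cite{L3} is used only for one explicit family of data at $\la=1$, to read off the positivity of the golden rule constant in our normalization.
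\end{rem}

\section{Transform of the equation}\label{sec:2}

In this section we write \eqref{eq:AH} as a semilinear system in $\cH$, separate the internal mode, and remove the long range quadratic terms. For functions on $(0,\I)$, the norm $\|\cdot\|_2$ and the product $\jb{\cdot,\cdot}$ refer to the measure $r\,dr$, and $\De=\p_r^2+r^{-1}\p_r$. Put
\[
G\gamma=(0,0,U\gamma,-\gamma'),\qquad Ju=(-u_3,0,u_1,0),\qquad H=G^*G=-\De+U^2.
\]
Then \eqref{eq:con} reads $G^*u=0$, $G^*p=-Ju\cdot p$, and \eqref{eq:AH} becomes
\EQ{\label{eq:sys}
\begin{cases}
\dot u=p+GA_0+A_0Ju,\\
\dot p=-Lu+Q(u)+C(u)+A_0Jp,
\end{cases}
\qquad (H+U\al)A_0=Ju\cdot p.}
Here $C$ is a homogeneous cubic polynomial with constant coefficients, $L=L_+\oplus L_-$,
\begin{align*}
L_+&=\begin{pmatrix}-\De+b^2+\frac\la2(3U^2-1)&-2bU\\-2bU&-\De+r^{-2}+U^2\end{pmatrix},\\
L_-&=\begin{pmatrix}-\De+b^2+\frac\la2(U^2-1)+U^2&-2U'\\-2U'&-\De+r^{-2}+U^2\end{pmatrix},
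\end{align*}
and
\EQ{\label{eq:Q}
Q_1&=-2\mu\be'+U\big(\be^2-\mu^2-\zeta^2-\tfrac\la2(3\al^2+\be^2)\big)+2b\al\zeta,\\
Q_2&=-2U\al\zeta+b(\al^2+\be^2),\\
Q_3&=2\mu\al'-(1+\la)U\al\be+2b\be\zeta,\\
Q_4&=\be\al'-\al\be'-2U\al\mu.}
The operator $L$ is a bounded symmetric perturbation of $-\De+r^{-2}$, and the vortex equation gives $LG=GH$.

\begin{lem}[\cite{L1,L2,L3}]\label{lem:known}
Let $\la=1$, so that $L_+=L_-$.

(1) The spectrum of $L_+$ consists of a simple eigenvalue $\om_1^2\in(0.77,0.78)$ and the purely absolutely continuous part $[1,\I)$. The lowest eigenvalue of $H$ is also $\om_1^2$, and $H$ has no threshold resonance, that is, $Hy=y$ has no bounded radial solution $y\ne0$. Moreover, $L_+=\mathcal D^*\mathcal D$ and $\mathcal D\mathcal D^*=\operatorname{diag}(\tilde H,H)$, where
\[
\mathcal D=\begin{pmatrix}\p_r-b&U\\U&\p_r+1/r\end{pmatrix},\qquad \tilde H=-\De+\frac{(2-a)^2}{r^2}+\frac{1+U^2}2.
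\]

(2) Let $Y=(Y_1,Y_2,0,0)$ be the normalized eigenfunction. There is $\Gamma_1>0$ such that, for small $\e>0$, the solution with $u(0)=2\e Y$, $\dot u(0)=0$ satisfies
\[
\jb{u(t),Y}^2+\om_1^{-2}\jb{\dot u(t),Y}^2\le\frac{5\e^2}{1+\Gamma_1\e^2t}\qquad(t\ge0).
\]
\end{lem}

For (1), see \cite[Theorem 1.1]{L1}, the remark following it, and \cite[Section 1]{L2}. Part (2) is a special case of the main theorem of \cite{L3}, where $\Gamma_1>0$ comes from \cite[Proposition 4.3]{L1}. For the solution in (2), the functions $\be,\mu,A_0$ vanish identically and $p=\dot u$.

At $\la=1$, the linearization $L_+$ of the static equations is invertible. It remains so on the equivariant functions in $e^{-c\jb{x}}H^k(\R^2)$ for small $c>0$. The implicit function theorem thus gives the vortex for $\la$ near $1$, depending continuously on $\la$ in these spaces. In particular $1-U$, $U'$ and $b$ decay exponentially, uniformly in $\la$, and the potentials in $L$ and $H$ vary continuously in $L^\I$.

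Hence for $\la$ near $1$ we have $L,H\ge1/2$, and the spectrum of each of $L_\pm$ in $(-\I,0.9]$ is one simple eigenvalue. For $L_+$ we call it $\om^2$, and we write $Y=(Y_1,Y_2,0,0)$ for the normalized eigenfunction. It is continuous in $\la$, and $Y,Y/r,Y'=O(e^{-cr})$ uniformly. For $L_-$ the eigenfunction is $G$ applied to the ground state of $H$, because $LG=GH$. Therefore
\[
\Pi:=1-GH^{-1}G^*-\jb{\cdot,Y}Y
\]
is an orthogonal projection commuting with $L$, and $\Pi G=0$, $\Pi\le 1_{(0.9,\I)}(L)$. Since $H:H^2\to L^2$ is invertible, the implicit function theorem also shows that any small data in $\cH$ can be put in Stuart's gauge by a small radial gauge transform.

For $\bff=(f^0,f^1)$ we set $\cA\bff=(f^1,-Lf^0)$ and
\[
[\bff]=(1+r^{-1})|f^0|+|\p_rf^0|+|f^1|,\qquad \|\bff\|_{\cH_s}=\|\jb{r}^s[\bff]\|_2.
\]
On $\cH=\cH_0$ we use the equivalent norm $\|\bff\|_\cH^2=\jb{Lf^0,f^0}+\|f^1\|_2^2$, for which $e^{t\cA}$ is unitary. The operators $\Pi$ and $J$ act on both entries of $\bff$. With $\bu=(u,p)$, the system \eqref{eq:sys} is
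\[
\dot\bu=\cA\bu+\bN,\qquad \bN=(GA_0,\,Q(u)+C(u))+A_0J\bu.
\]
Since $\|u\|_{L^\I}^2\le2\|u'\|_2\|u/r\|_2$, the maps $\bu\mapsto A_0\in H^2(\R^2)$ and $\bu\mapsto\bN\in\cH$ are smooth on a small ball of $\cH$. So \eqref{eq:sys} is locally well-posed there. The constraints propagate, because $h=G^*u$ satisfies $\dot h=G^*p+Ju\cdot p$ and $\ddot h-\De h+|\phi|^2h=0$. Under the constraints, the conserved energy is
\EQ{\label{eq:energy}
\mathcal E=\mathcal E(\text{vortex})+\pi\|\bu\|_\cH^2+O(\|\bu\|_\cH^3).}
Thus the solution is global, $\bu\in C(\R;\cH)$, and $\|\bu(t)\|_\cH\lec\e$.

We separate the internal mode by setting
\[
q=\jb{u,Y},\qquad z=\jb{p,Y}+i\om q,\qquad \bv=(v,v^1)=\bu-(qY,\jb{p,Y}Y).
\]
Then $\|\bu\|_\cH^2=|z|^2+\|\bv\|_\cH^2$ and
\EQ{\label{eq:zv}
|\dot z-i\om z|\lec\|\bN\|_\cH,\qquad \dot\bv=\cA\bv+\bN^\perp,}
where $\perp$ removes the $Y$ component of both entries.

Next we move the exterior region to the line. Fix a smooth $\chi$ with $\chi=0$ for $r\le1$ and $\chi=1$ for $r\ge2$. On $\R$, let $\La=\operatorname{diag}(\La_j)$ with $\La_j=(m_j^2-\p_r^2)^{1/2}$, and let $\|h\|_{L^2_s}=\|\jb{r}^sh\|_{L^2(\R,dr)}$. Define the real linear maps
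\[
\cT\bff=\chi r^{1/2}f^1+i\La(\chi r^{1/2}f^0),\qquad \cS h=\chi r^{-1}(\La^{-1}\im h,\ \re h).
\]
Fourier multipliers in the class $S^0$ are bounded on every $L^2_s$. For $r\ge1$, the difference $r^{1/2}Lr^{-1/2}-\La^2$ is a potential of size $O(r^{-2})$. Hence the following maps are bounded for all $s\in\R$:
\EQ{\label{eq:ST}
&\cT:\cH_s\to L^2_s,\qquad\quad\ \ \cT\cA-i\La\cT:\cH_s\to L^2_{s+2},\\
&\cS:L^2_s\to\cH_{s+1/2},\qquad \cA\cS-\cS i\La:L^2_s\to\cH_{s+3/2}.}
Put $W=\cT\bv$ and $w=\chi r^{1/2}v=\La^{-1}\im W$. Then
\[
\dot W=i\La W+g_1+g_2,\qquad g_1=(\cT\cA-i\La\cT)\bv,\quad g_2=\cT\bN^\perp.
\]

Let $Q^\I$ be \eqref{eq:Q} with $U=1$ and $b=0$. The long range part of $Q(v)$ is $\chi r^{-1}Q^\I(w)$. We modify it in two ways in order to gain a derivative. First, the gauge condition says that $w_4'$ is close to $-w_3$, so that $w_4$ is close to
\[
\tilde w_4:=\La_4^{-2}(w_4+w_3').
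\]
Second, we may subtract any $G\gamma$, since $\Pi G=0$. We take $\gamma=\chi r^{-1}\varphi'$ with $\varphi=\La_4^{-2}Q^\I_4(w)$. Accordingly, we set
\[
\tilde Q=\big(Q_1^\I(w)+2(w_4-\tilde w_4)w_3',\ \ Q_2^\I(w),\ \ Q_3^\I(w)-2(w_4-\tilde w_4)w_1'-\varphi',\ \ \varphi\big),
\]
and we define the remainder $\bR_0$ by
\EQ{\label{eq:R0}
(0,Q(v))=\cS\tilde Q+(0,G\gamma)+\bR_0.}

Write $W^+=W$ and $W^-=\bar W$. Each component $\tilde Q_{j_0}$ is a finite sum of terms
\[
n_0(-i\p_r)\big[n_1(-i\p_r)W_{j_1}^{\iota_1}\cdot n_2(-i\p_r)W_{j_2}^{\iota_2}\big],\qquad \iota_1,\iota_2\in\{\pm\},
\]
with symbols $n_l\in S^{-s_l}(\R)$, where
\EQ{\label{eq:orders}
(s_0,s_1,s_2)\in\{(0,1,1),\ (0,2,0),\ (1,1,0)\}.}
The three cases come from $ww$, from $\tilde w_4w'$, and from $\varphi,\varphi'$. The resonance function of such a term is
\[
\Phi=\iota_1\La_{j_1}(\xi_1)+\iota_2\La_{j_2}(\xi_2)-\La_{j_0}(\xi_1+\xi_2).
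\]
It does not vanish, see \eqref{eq:phase} below. We divide the symbol of each term by $i\Phi$, sum, and symmetrize. This defines a symmetric real bilinear operator $\Om$ such that
\[
(\p_t-i\La)\Om(W,W)=\tilde Q+2\Om(g_1+g_2,W).
\]
The identity is immediate for dyadic pieces of $W$. It extends to $W$ because $\Om$ is bounded from $L^2\times L^2$ to $L^2$, by Lemma \ref{lem:mult} and Bernstein's inequality.

Applying $\Pi$ to \eqref{eq:zv}, we arrive at the transformed equation
\EQ{\label{eq:NF}
(\p_t-\cA)(\bv-\bB)=\Pi\big(q^2(0,F)+\bR_2+\bR_3\big),\qquad F:=Q(Y),}
where $\bv-\bB\in\Pi\cH$, and the boundary, bilinear and cubic terms are
\begin{align*}
\bB&=\Pi\cS\Om(W,W)+(1-\Pi)\bv,\\
\bR_2&=\bR_0+(0,Q(u)-Q(v)-q^2F)+(\cA\cS-\cS i\La)\Om(W,W)-2\cS\Om(g_1,W),\\
\bR_3&=(0,C(u))+A_0J\bu-2\cS\Om(g_2,W).
\end{align*}

\section{Strichartz estimates and nonlinear estimates}

Let $P_k$, $k\ge0$, be the inhomogeneous Littlewood--Paley projections on $\R$, where the symbol of $P_0$ is $1$ on $[-1,1]$ and is supported in $[-2,2]$. For the radiation we use the norms
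\begin{align*}
\|\bff\|_{X_1}&=\|\bff\|_{\cH_{-1/2}}+\|P_{>0}\cT\bff\|_{L^2_{-1/3}}+\sup_k2^{-7k/8}\|P_k\cT\bff\|_{L^\I},\\
\|\bff\|_{X_2}&=\|\bff\|_{\cH_{-3/4}}+\|P_{>0}\cT\bff\|_{L^2_{-2/5}}.
\end{align*}
We have $\cH\subset X_1\subset X_2$. Summing over $k$ for $r\ge2$, and using the $\cH_{-1/2}$ norm for $r\le 2$, we get
\EQ{\label{eq:Linf}
\|\jb{r}^{1/2}f^0\|_{L^\I}\lec\|\bff\|_{X_1}.}
The spaces for the solution and for the source are
\begin{align*}
X&=L^\I_t\cH\cap L^4_tX_1\cap L^{8/3}_tX_2,\\
\cY&=L^2_t\cH_{5/4}+L^{8/5}_t\cH_{3/4}+L^{4/3}_t\cH_{1/2}+L^{8/7}_t\cH_{1/4}.
\end{align*}

\subsection{Linear estimates}
Put $\rho=\jb{r}^{-5/4}$ and $(\ell_1,\dots,\ell_4)=(0,1,0,1)$. For $r\ge1$, the operator $L$ differs from $\operatorname{diag}(-\De+\ell_j^2r^{-2}+m_j^2)$ by an exponentially decaying potential. We begin with a version of Agmon's compactness argument \cite{Ag} which is uniform at the thresholds $\la$ and $1$.

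\begin{lem}\label{lem:res}
For $\la$ close to $1$ we have
\EQ{\label{eq:kato}
\|\rho e^{it\sqrt L}\Pi f\|_{L^2_tL^2}\lec\|f\|_2.}
The spectral measure of $\Pi F$ for $\sqrt L$ has a bounded density $\nu(\sigma)$, supported in $\sigma\ge0.9$. There is $\Gamma\ge0$ such that $\nu(\sigma)\to\Gamma$ as $(\la,\sigma)\to(1,2\om_1)$.
\end{lem}

\begin{proof}
We claim that, uniformly for $\la$ close to $1$,
\EQ{\label{eq:LAP}
\|\rho(L-\tau)^{-1}\rho\|_{L^2\to L^2}\lec|\tau|^{-1/2}\qquad(\re\tau\ge0.9,\ 0<\im\tau\le1).}
For $\re\kappa>0$, the kernel of $(-\De+\ell^2r^{-2}+\kappa^2)^{-1}$ is
\[
\mathcal K_\ell(r,s)=I_\ell(\kappa r_<)K_\ell(\kappa r_>),\qquad r_<=\min(r,s),\quad r_>=\max(r,s),
\]
and $|\mathcal K_1|\lec\min(1,|\kappa|^{-1}(rs)^{-1/2})$. So $\jb{r}^{-1}\mathcal K_1\jb{s}^{-1}$ has Hilbert--Schmidt norm $O(|\kappa|^{-1})$. As $L=-\De+r^{-2}+m^2+O(\jb{r}^{-2})$, the Born series gives \eqref{eq:LAP} for large $|\tau|$.

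Now let $\la_n\to1$ and $\tau_n\to\tau$, with $\tau_n$ as in \eqref{eq:LAP}. Let $y_n=(L_{\la_n}-\tau_n)^{-1}f_n$, and assume that $\rho^{-1}f_n\to\rho^{-1}f$ in $L^2$ and that $\rho y_n$ is bounded in $L^2$. By elliptic regularity, a subsequence converges locally to a solution $y$ of $(L_{\la=1}-\tau)y=f$ with locally finite energy. Each component satisfies
\EQ{\label{eq:rep}
\chi y_{n,j}(r)=\int_1^\I\mathcal K_{\ell_j}(r,s)h_{n,j}(s)\,s\,ds,\qquad \kappa^2=m_j^2-\tau_n.}
Here $h_n$ consists of $\chi f_n$, the commutator with $\chi$, and the exponentially decaying potential terms. So $\rho^{-1}h_n$ converges in $L^2$ to some $\rho^{-1}h$. If $\ell_j=0$, then letting $r\to0$ in \eqref{eq:rep} gives
\EQ{\label{eq:mom}
\int_1^\I K_0(\kappa s)h_{n,j}(s)\,s\,ds=0,}
so we may replace $\mathcal K_0$ by $\mathcal K_0-K_0(\kappa s)$. For $r,s\ge1$ and bounded $\kappa$, this kernel is $O(1+\log r_>)$, as one sees by separating the cases $|\kappa|r_>\le1$ and $|\kappa|r_>\ge1$. As $\kappa\to0$ it tends to $\log(s/r_>)$, while $\mathcal K_1\to r_</(2r_>)$. By dominated convergence, $\rho y_n\to\rho y$ in $L^2$, and \eqref{eq:rep} passes to the limit.

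We show that $f=0$ implies $y=0$. In this case $h$ decays exponentially, and $y/r$, $y'$ are bounded near $r=0$. There are three cases.

If $\tau\notin[1,\I)$, then $y\in L^2$, so $y=0$ by Lemma \ref{lem:known}.

If $\tau=1+k^2$ with $k>0$, then $(y,y')=r^{-1/2}e^{ikr}(c,ikc)+O(r^{-3/2})$ for some $c\in\C^4$. The quantity $\im(r\bar y\cdot y')$ is constant and vanishes at $r=0$. Hence $c=0$, so $y\in L^2$ and again $y=0$.

If $\tau=1$, we divide \eqref{eq:mom} by $\log|\kappa|$ and get $\int h_j\,s\,ds=0$ when $\ell_j=0$. Then the limit of \eqref{eq:rep} shows that $y$ and $y'$ are bounded. So $\mathcal D$, applied to either block of $y$, gives bounded solutions of $\tilde Hy^1=y^1$ and $Hy^2=y^2$. The solutions of the first equation which are bounded near $0$ are the multiples of $rU$, so $y^1=0$. Lemma \ref{lem:known} gives $y^2=0$. Since $y=Ly$ and $L_\pm=\mathcal D^*\mathcal D$, we get $y=0$.

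If \eqref{eq:LAP} failed, we would have such a sequence with $\|\rho y_n\|_2=1$ and $f=0$, which is impossible. By Stone's formula, \eqref{eq:LAP} bounds the spectral density of $\Pi\rho f$ for $\sqrt L$ by $C\|f\|_2^2$. This is equivalent to \eqref{eq:kato}, by Kato's theorem \cite{Ka}.

Since $F_3=F_4=0$, we have $\Pi F=1_{(0.9,\I)}(L)F$. So for $\sigma^2>0.9$ we may take
\[
\nu(\sigma)=\frac{2\sigma}\pi\limsup_{\delta\to+0}\im\jb{(L-\sigma^2-i\delta)^{-1}F,F}.
\]
Apply the above argument with $f_n=F_{\la_n}$ and $\tau=4\om_1^2>1$. The difference of two subsequential limits satisfies the limit of \eqref{eq:rep} with $f=0$, so it vanishes. Hence $\jb{y_n,f_n}$ has a limit independent of the sequence, which gives the last assertion.
\end{proof}

We pass from local decay to Strichartz estimates as in \cite{RS,Mi}. We use the Christ--Kiselev lemma \cite{CK}: an integral operator in time which is bounded from $L^{l_1}_t$ to $L^{l_2}_t$, with $l_1<l_2$ and values in Banach spaces, remains bounded when its kernel is restricted to $s<t$.

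\begin{lem}\label{lem:str}
For $\la$ close to $1$ we have
\[
\|e^{t\cA}\Pi\bff\|_{X\cap L^2_t\cH_{-5/4}}\lec\|\bff\|_\cH,\qquad
\Big\|\int_0^te^{(t-s)\cA}\Pi\mathbf h(s)ds\Big\|_X\lec\|\mathbf h\|_\cY.
\]
\end{lem}

\begin{proof}
Let $\|\bff\|_\cH=1$ and $\mathbf y=(y,\dot y)=e^{t\cA}\Pi\bff$. By \eqref{eq:kato}, $\rho y$ and $\rho\dot y$ are bounded in $L^2_tL^2$. Multiplying $\ddot y+Ly=0$ by $\rho^2y$ and integrating, we get $\|\mathbf y\|_{L^2_t\cH_{-5/4}}\lec1$.

\emph{Step 1: free waves in the plane.} Let $\ell\in\{0,1\}$, and let $f$ be $e^{i\ell\theta}$ times a radial function. With its Hankel transform $\tilde f$, we have
\[
V(t)f:=e^{it\sqrt{m_j^2-\De}}f=e^{i\ell\theta}\int_0^\I e^{it\La_j(k)}J_\ell(kr)\tilde f(k)\,k\,dk.
\]
We claim that
\EQ{\label{eq:flat}
&\|\rho Vf\|_{L^2_tL^2_x}+\|\jb{r}^{-3/4}Vf\|_{L^{8/3}_tL^2_x}\lec\|f\|_{L^2},\\
&\|r^{1/2}Vf\|_{L^4_tL^\I_x}\lec\|f\|_{H^1}.}
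Plancherel in $t$ and the bound $J_\ell(x)^2\lec\jb{x}^{-1}$ give
\[
\int|Vf|^2dt\lec\int\jb{k}\jb{kr}^{-1}|\tilde f(k)|^2k\,dk,
\]
which implies the first estimate. Split $f=\sum_{N\le1}f_N$ dyadically, with $k\sim N$ for $N<1$ and $k\gtrsim1$ for $N=1$. On the set $\jb{r}\sim R$, the last display and Bernstein's inequality give
\[
\|Vf_N\|_{L^2_tL^2_x}\lec R\jb{RN}^{-1/2}\|f_N\|_{L^2},\qquad \|Vf_N\|_{L^\I_tL^2_x}\lec\min(1,RN)\|f_N\|_{L^2}.
\]
Hence on this set
\[
R^{-3/4}\|Vf_N\|_{L^{8/3}_tL^2_x}\lec\min\big((RN)^{1/4},(RN)^{-3/8}\big)\|f_N\|_{L^2}.
\]
Minkowski's inequality and Schur's test yield the second estimate. For the third, restrict $f$ to $k\le N$, where now $N\ge1$. The $TT^*$ kernel of $f\mapsto r^{1/2}Vf$ is
\[
\int_0^Ne^{it\La_j(k)}(kr)^{1/2}J_\ell(kr)\,(ks)^{1/2}J_\ell(ks)\,dk.
\]
We can write $x^{1/2}J_\ell(x)=\re(e^{ix}h_\ell(x))$ with $h_\ell$ of bounded variation on $(0,\I)$. Since $\La_j''\gtrsim N^{-3}$, van der Corput's lemma bounds the kernel by $CN^{3/2}|t|^{-1/2}$. The Hardy--Littlewood--Sobolev inequality gives $\|r^{1/2}Vf\|_{L^4_tL^\I_x}\lec N^{3/4}\|f\|_{L^2}$, and a dyadic sum proves \eqref{eq:flat}.

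\emph{Step 2: the exterior equation in the plane.} The function $\psi_j=e^{i\ell_j\theta}\chi y_j$ satisfies
\EQ{\label{eq:ext}
\|\rho^{-1}(\p_t^2-\De+m_j^2)\psi_j\|_{L^2_tL^2_x}\lec\|\mathbf y\|_{L^2_t\cH_{-5/4}}\lec1.}
We apply \eqref{eq:flat}, the dual of its first estimate, and the Christ--Kiselev lemma. For $\nabla\psi_j$ we note that $\nabla(m_j^2-\De)^{-1/2}$ is bounded on the weighted $L^2$ spaces. In the region $r\le2$ we interpolate between local decay and the energy bound. We obtain
\EQ{\label{eq:step2}
\|r^{1/2}y\|_{L^4_tL^\I}+\|\mathbf y\|_{L^{2/s}_t\cH_{-s}}\lec1\qquad(0\le s\le3/4),}
first for $s=3/4$, and then for smaller $s$ by H\"older's inequality and the energy bound.

\emph{Step 3: the exterior equation on the line.} By \eqref{eq:ST}, $(\p_t-i\La)\cT\mathbf y$ is bounded in $L^2_tL^2_{3/4}$. If $\hat f$ is supported in $|\xi|\ge1$, Plancherel in $t$ gives $\|e^{it\La}f\|_{L^\I_rL^2_t}\lec\|f\|_{L^2}$. So $e^{it\La}f$ is bounded in $L^2_tL^2_{-8/15}$, and by H\"older also in $L^{8/3}_tL^2_{-2/5}\cap L^4_tL^2_{-1/3}$. The same $TT^*$ argument as above gives
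\[
\|P_ke^{it\La}f\|_{L^4_tL^\I}\lec2^{3k/4}\|f\|_{L^2}.
\]
By duality and the Christ--Kiselev lemma, $P_{>0}\cT\mathbf y$ obeys all the bounds required in $X$.

It remains to bound $P_0\cT\mathbf y$ in $L^4_tL^\I$. Its imaginary part is controlled by \eqref{eq:step2}. For the real part, write $\dot y=L\tilde y$. Then $\tilde y$ is another solution in the range of $\Pi$ with bounded energy, so it satisfies \eqref{eq:step2}. Moving the derivatives in $L$ onto the kernel of $P_0$, we get $\|P_0(\chi r^{1/2}L\tilde y)\|_{L^\I}\lec\|r^{1/2}\tilde y\|_{L^\I}$. This proves the homogeneous estimate.

\emph{Step 4: the Duhamel term.} The inner product of $\cH$ is bounded on $\cH_s\times\cH_{-s}$. By duality, local decay and \eqref{eq:step2} give $\|\int e^{-s\cA}\Pi\mathbf h\,ds\|_\cH\lec\|\mathbf h\|_\cY$. The time exponents are at most $2$ in $\cY$ and at least $8/3$ in $X$, so the Christ--Kiselev lemma applies.
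\end{proof}

\subsection{Bilinear terms}
The remaining estimates in this section are at a fixed time. Put
\[
d_1=|z|+\|\bv\|_{X_1},\qquad d_2=\|\bv\|_{X_2}.
\]
Then $d_2\lec d_1\lec\e$, and by \eqref{eq:Linf},
\EQ{\label{eq:u}
|u|+|v|\lec d_1\jb{r}^{-1/2},\qquad \|\bu\|_{\cH_{-1/2}}\lec d_1.}
The next lemma says that $\Om$ gains almost one derivative in the input of lower frequency.

\begin{lem}\label{lem:mult}
For $s,\sigma\in\R$ and $l\ge k-1$ we have
\[
\|\Om(P_kf,P_{\ge l}h)\|_{L^2_{s+\sigma}}\lec\jb{k}2^{-k}\|\jb{r}^\sigma P_kf\|_{L^\I}\|h\|_{L^2_s}.
\]
\end{lem}

\begin{proof}
Write $\Phi=\tau_0+\tau_1+\tau_2$, where $\tau_i=\pm(M_i^2+\xi_i^2)^{1/2}$, $\xi_0+\xi_1+\xi_2=0$ and $M_i\in\{1,\sqrt\la\}$. With $c=M_0^2-M_1^2-M_2^2$, we have
\EQ{\label{eq:phase}
&\Phi\cdot(\tau_1+\tau_2-\tau_0)(2\tau_1\tau_2+c+2\xi_1\xi_2)=\Theta,\\
&\Theta:=4M_1^2M_2^2-c^2+4(M_2^2\xi_1^2+M_1^2\xi_2^2-c\,\xi_1\xi_2).}
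For $1/4<\la<4$ the masses satisfy the strict triangle inequalities, that is, $|c|<2M_1M_2$. Hence $\Theta\sim1+\xi_1^2+\xi_2^2$ and $1/\Theta\in S^{-2}(\R^2)$.

We measure a symbol on $\R^2$ by $\int\jb{y}^{|s|+|\sigma|}|dK(y)|$, where the measure $K$ is its inverse Fourier transform. This norm is submultiplicative up to a constant. A symbol of order $n$ in one of the $\xi_i$, or in $(\xi_1,\xi_2)$, smoothly cut off to $\jb{\xi}\sim2^j$, has norm $O(2^{nj})$. So on the region $\jb{\xi_i}\sim2^{k_i}$, $i=0,1,2$, formula \eqref{eq:phase} bounds the norm of $1/\Phi$ by
\[
C2^{k_1+k_2-k_{\max}}\le C2^{\min(k_1,k_2)}.
\]
The three indices play the same role in $\Phi$, so the norm is $O(2^{k_{\min}})$. By \eqref{eq:orders},
\[
s_0k_0+s_1k_1+s_2k_2\ge k_{\min}+\min(k_1,k_2).
\]
Thus the localized symbols of $\Om$ have norm $O(2^{-\min(k_1,k_2)})$. Minkowski's inequality gives, for $k_2\ge k-1$,
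\[
\|P_{k_0}\Om(P_kf,P_{k_2}h)\|_{L^2_{s+\sigma}}\lec2^{-k}\|\jb{r}^\sigma P_kf\|_{L^\I}\|P_{k_2}h\|_{L^2_s}.
\]
There are $O(\jb{k})$ nonzero terms with $k_2\le k+5$. In the others $|k_0-k_2|\le2$, and we sum them using $\|h\|_{L^2_s}^2\sim\sum_j\|P_jh\|_{L^2_s}^2$.
\end{proof}

We split $\Om(h,W)=\Om_{HL}(h)+\Om_{LH}(h)$, where
\[
\Om_{HL}(h)=\sum_k\Om(P_kW,P_{\ge k-1}h),\qquad \Om_{LH}(h)=\sum_k\Om(P_kh,P_{\ge k+2}W).
\]
Since $\|P_kW\|_{L^\I}\le2^{7k/8}d_1$ and $P_{\ge k+2}=P_{\ge k+2}P_{>0}$, the lemma gives
\EQ{\label{eq:Om}
\|\Om_{HL}(h)\|_{L^2_s}&\lec d_1\|h\|_{L^2_s},\\
\|\Om_{LH}(h)\|_{L^2_{s+\sigma}}&\lec\sup_k2^{-7k/8}\|\jb{r}^\sigma P_kh\|_{L^\I}\,\|P_{>0}W\|_{L^2_s}.}
In particular,
\EQ{\label{eq:OmW}
\|\Om(W,W)\|_{L^2_s}\lec d_1\|\bv\|_{\cH_s}.}

\begin{lem}\label{lem:bi}
We have $\|\bR_2\|_{\cH_{3/4}}\lec d_1d_2$.
\end{lem}

\begin{proof}
Note that $\jb{r}^{-3/2}[\bv]$, with the weight $\jb{r}^{3/4}$, has $L^2$ norm at most $d_2$. The term $\bR_0$ in \eqref{eq:R0} consists of three errors. First, by \eqref{eq:Q} and \eqref{eq:u},
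\[
|Q(v)-\chi r^{-1}Q^\I(w)|\lec\jb{r}^{-1}|v|[\bv]\lec d_1\jb{r}^{-3/2}[\bv].
\]
Second, $G^*v=0$ gives $|w_4'+w_3|\lec d_1\jb{r}^{-1}$. We have $w_4-\tilde w_4=-\p_r\La_4^{-2}(w_4'+w_3)$, and the kernel of $\p_r\La_4^{-2}$ is $O(e^{-|r|})$. So $|w_4-\tilde w_4|\lec d_1\jb{r}^{-1}$ and
\[
\chi r^{-1}|w_4-\tilde w_4||w'|\lec d_1\jb{r}^{-3/2}[\bv].
\]
Third, since $Q_4^\I(w)=\varphi-\varphi''$,
\[
\chi r^{-1}\big(0,0,\varphi',Q_4^\I(w)-\varphi\big)-G\gamma=\big(0,0,(1-U)\chi r^{-1},(\chi r^{-1})'\big)\varphi'.
\]
This is $O(r^{-2}|\varphi'|)$ and is supported in $r\ge1$. Its contribution is at most
\[
C\|\varphi'\|_{L^2_{-3/4}}\lec\|Q_4^\I(w)\|_{L^2_{-3/4}}\lec d_1d_2.
\]

The mixed term $Q(u)-Q(v)-q^2F$ is $O(|z|e^{-cr}[\bv])$. The commutator term is bounded by \eqref{eq:ST} and \eqref{eq:OmW} with $s=-3/4$. Finally, $\|g_1\|_{L^2_{5/4}}\lec d_2$ by \eqref{eq:ST}, and hence $\|\jb{r}^{5/4}P_kg_1\|_{L^\I}\lec2^{k/2}d_2$. By \eqref{eq:Om} we get $\|\Om(g_1,W)\|_{L^2_{1/4}}\lec d_1d_2$, and $\cS$ maps $L^2_{1/4}$ to $\cH_{3/4}$.
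\end{proof}

\subsection{Boundary terms}

\begin{lem}\label{lem:bd}
We have $\|\bB\|_\cH\lec d_1^2$.
\end{lem}

\begin{proof}
By \eqref{eq:ST} and \eqref{eq:OmW} with $s=-1/2$, we have $\|\cS\Om(W,W)\|_\cH\lec d_1^2$. The constraints give $(1-\Pi)\bv=(0,-GH^{-1}(Ju\cdot p))$, and $\|Ju\cdot p\|_2\lec d_1^2$ by \eqref{eq:u}.
\end{proof}

\subsection{Cubic terms}
Here we need some spatial decay of the quadratic expressions. We measure it by
\[
\|h\|_Z=\|h\|_2+\sup_{y\in\R}\jb{y}^{1/6}\|\jb{r-y}^{-1}h\|_2.
\]

\begin{lem}\label{lem:cub}
We have $\|[\bN]\|_Z\lec d_1^2$. Moreover $\bR_3=\bR_3'+\bR_3''$, where
\[
\|\bR_3'\|_{\cH_{1/2}}\lec d_1^3,\qquad \|\bR_3''\|_{\cH_{1/4}}\lec d_1^2d_2.
\]
\end{lem}

\begin{proof}
Since $r^{1/2}\cS W=\chi^2\bv$, we can write $\bu=\bu^\flat+\bu^\sharp$ with
\[
\bu^\flat=(\bu-\bv)+r^{1/2}\cS P_0W,\qquad \bu^\sharp=(1-\chi^2)\bv+r^{1/2}\cS P_{>0}W.
\]
By the definition of the norms,
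\EQ{\label{eq:split}
[\bu^\flat]\lec d_1\jb{r}^{-1/2},\qquad \|\bu^\sharp\|_{\cH_{-1/3}}\lec d_1,\qquad \|\bu^\sharp\|_{\cH_{-2/5}}\lec d_2.}
We combine this with \eqref{eq:u} and $\jb{y}^{1/6}\jb{r-y}^{-1}\lec\jb{r}^{1/6}\jb{r-y}^{-5/6}$ to get
\EQ{\label{eq:Z}
\|\jb{r}^{-1/2}[\bu]\|_Z\lec d_1,\qquad \||u|[\bu]\|_Z\lec d_1^2.}

Next we estimate $A_0$. Let $\varrho=1$ or $\varrho=\jb{c(r-y)}^{-1}$ with a small fixed $c>0$, so that $|\varrho'|\le c\varrho$. The operator $H+U\al$ is coercive on $H^1$. Testing the equation of $A_0$ with $\varrho^2A_0$ gives
\[
\|\varrho A_0\|_2+\|\varrho A_0'\|_2\lec\|\varrho\,Ju\cdot p\|_2.
\]
The equation and interior regularity give the same bound for $A_0''$ and $A_0'/r$. By \eqref{eq:Z}, and the Sobolev inequality on unit intervals and near the origin,
\EQ{\label{eq:A0}
\big\||A_0|+(1+r^{-1})|A_0'|+|A_0''|\big\|_Z\lec d_1^2,\qquad |A_0|+|A_0'|\lec d_1^2\jb{r}^{-2/3}.}
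Now \eqref{eq:Z} and \eqref{eq:A0} imply $\|[\bN]\|_Z+\|[\bN^\perp]\|_Z\lec d_1^2$. Multipliers in $S^0$ are bounded on $L^2$ with the weight $\jb{r-y}^{-1}$, uniformly in $y$. So $g_2=\cT\bN^\perp$ satisfies the corresponding bound on the line. By the Schwarz inequality,
\EQ{\label{eq:g2}
\|g_2\|_{L^2_0}\lec d_1^2,\qquad \|\jb{r}^{1/6}P_kg_2\|_{L^\I}\lec2^{k/2}d_1^2.}

We set
\[
\bR_3'=(0,C(u))+A_0J\bu^\flat-2\cS\Om_{HL}(g_2),\qquad \bR_3''=A_0J\bu^\sharp-2\cS\Om_{LH}(g_2).
\]
The first term of $\bR_3'$ is bounded by \eqref{eq:u}. The second is bounded by \eqref{eq:split} and the $L^2$ bound in \eqref{eq:A0}. For the third, \eqref{eq:Om} and \eqref{eq:g2} give $\|\Om_{HL}(g_2)\|_{L^2_0}\lec d_1^3$, and we apply \eqref{eq:ST}.

For $\bR_3''$, the pointwise bound in \eqref{eq:A0} and \eqref{eq:split} give $\|A_0J\bu^\sharp\|_{\cH_{4/15}}\lec d_1^2d_2$. By \eqref{eq:Om} with $(s,\sigma)=(-2/5,1/6)$ and \eqref{eq:g2},
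\[
\|\cS\Om_{LH}(g_2)\|_{\cH_{4/15}}\lec\|\Om_{LH}(g_2)\|_{L^2_{-7/30}}\lec d_1^2d_2.
\]
Since $4/15>1/4$, the lemma follows.
\end{proof}

\section{Proof of Theorem \ref{thm}}

By time reversal it suffices to consider $t\ge0$. All time norms are taken over $(0,T)$, and we put
\[
M=M(T)=\|\bv\|_X+\|z\|_{L^4}^2.
\]
This is continuous in $T$, with $M(+0)\lec\e$. Suppose that $M\le1$. Then $\|d_1\|_{L^4}\lec M^{1/2}$ and $\|d_2\|_{L^{8/3}}\le M$. Lemmas \ref{lem:bi}--\ref{lem:cub} and H\"older's inequality in time give
\EQ{\label{eq:all}
\|\bR_2+\bR_3\|_\cY\lec M^{3/2},\qquad \|\bB\|_{L^\I_t\cH}\lec\e^2,\qquad \|\bB\|_{L^2_t\cH}\lec M.}
In particular $\|\bB\|_X\lec\e^2+\e^{1/2}M^{3/4}\lec\e+M^{3/2}$. Applying Lemma \ref{lem:str} to \eqref{eq:NF}, we obtain
\begin{gather}
\|\bv\|_X\lec\e+\|z\|_{L^4}^2+M^{3/2},\label{eq:A}\\
\|e^{-T\cA}\bv(T)-\bv(0)-\mathbf I\|_\cH\lec\e^2+M^{3/2},\qquad \mathbf I:=\int_0^Te^{-t\cA}(0,\Pi F)\,q(t)^2dt.\label{eq:B}
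\end{gather}

We now compute the energy $\|\mathbf I\|_\cH^2$ emitted by the internal mode. Let $\hat h(\sigma)=\int_0^Te^{-it\sigma}h(t)dt$. The isometry $\bff\mapsto f^1+i\sqrt Lf^0$ turns $e^{t\cA}$ into $e^{it\sqrt L}$, so
\[
\|\mathbf I\|_\cH=\|\nu^{1/2}\widehat{q^2}\|_{L^2(\R)},\qquad 4\om^2q^2=2|z|^2-z^2-\bar z^2.
\]
Let $(h,\sigma_h)$ be one of $(z^2,2\om)$, $(|z|^2,0)$, $(\bar z^2,-2\om)$. By \eqref{eq:zv} and Lemma \ref{lem:cub}, we have $|h|\lec\e^2$ and $|\dot h-i\sigma_hh|\lec\e d_1^2$. Integration by parts and Plancherel give, for $0<\delta\le1/2$,
\[
\|\hat h\|_{L^2(|\sigma-\sigma_h|\ge\delta)}\lec\delta^{-1}\e(\e+M).
\]
Recall that $\nu$ is bounded and supported in $\sigma\ge0.9$. With $\eta=\sup_{|\sigma-2\om|<\delta}|\nu(\sigma)^{1/2}-\Gamma^{1/2}|$, it follows that
\EQ{\label{eq:C}
\Big|\frac{4\om^2}{\sqrt{2\pi}}\|\mathbf I\|_\cH-\Gamma^{1/2}\|z\|_{L^4}^2\Big|\le\eta\|z\|_{L^4}^2+C\delta^{-1}\e(\e+M).}
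By Lemma \ref{lem:res}, $\eta\to0$ as $(\la,\delta)\to(1,0)$.

Next we check that $\Gamma>0$. Suppose that $\Gamma=0$. Take $\la=1$, the solution in Lemma \ref{lem:known}(2), and $T=4/(\Gamma_1\e^2)$. Then $\bv(0)=0$, $|z(0)|=2\om_1\e$ and $|z(T)|\le\om_1\e$. So the conservation of \eqref{eq:energy} forces $\|\bv(T)\|_\cH\ge\om_1\e$ for small $\e$. On the other hand, $\|z\|_{L^4}^2\lec\e^2T^{1/2}\lec\e$, so \eqref{eq:A} and continuity give $M\lec\e$. Then \eqref{eq:B} and \eqref{eq:C} yield
\[
\|\bv(T)\|_\cH\lec\eta\e+\delta^{-1}\e^2+\e^{3/2}.
\]
Choosing first $\delta$ and then $\e$ small, we reach a contradiction.

Now fix $\delta$ and a neighborhood of $\la=1$ on which $\eta\le\Gamma^{1/2}/2$, and return to a general solution. Since $\|\bv(t)\|_\cH\lec\e$, \eqref{eq:B} gives $\|\mathbf I\|_\cH\lec\e+M^{3/2}$. By \eqref{eq:C}, the same bound holds for $\|z\|_{L^4}^2$. Together with \eqref{eq:A}, this gives $M\lec\e+M^{3/2}$. By continuity, for small $\e$,
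\EQ{\label{eq:final}
\|\bv\|_{X(0,\I)}+\|z\|_{L^4(0,\I)}^2\lec\e.}
As $d\lec d_1$ by \eqref{eq:u}, we get $\int_0^\I d^4dt\lec\e^2$. Also $z(t)\to0$, since $z$ is Lipschitz and belongs to $L^4$.

By \eqref{eq:all} and \eqref{eq:final}, the norm of $q^2(0,F)+\bR_2+\bR_3$ in $\cY(T,\I)$ tends to $0$ as $T\to\I$. By \eqref{eq:NF} and Lemma \ref{lem:str}, there is $\bu_+\in\Pi\cH$ such that
\[
\|\bv(t)-\bB(t)-e^{t\cA}\bu_+\|_\cH\to0.
\]
The function $\|e^{t\cA}\bu_+\|_{X_1}$ is uniformly continuous and belongs to $L^4$, so it tends to $0$. Lemma \ref{lem:bd} then gives $d_1\le o(1)+C\e d_1$. Hence $d_1(t)\to0$, and therefore
\[
d(t)\to0,\qquad \|\bu(t)-e^{t\cA}\bu_+\|_\cH\to0,\qquad \|\dot u(t)-p(t)\|_2\lec d_1(t)^2\to0.
\]

Finally, let $(y,\dot y)=e^{t\cA}\bu_+$. Its part $(1-\chi)(y,\dot y)$ tends to $0$ in $\cH$. By \eqref{eq:ext} and the dual of the first estimate in \eqref{eq:flat}, each $e^{i\ell_j\theta}\chi y_j$ is asymptotic in $H^1\times L^2$ to a free wave $\Psi_j^+$ of mass $m_j$. This proves \eqref{eq:scat}. Uniqueness of $\Psi^+$ follows from the conservation of the free energy. \qed

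\end{document}
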